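\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Pro}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\Or}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\mm}{\mathfrak m}
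\newcommand{\Pe}{\mathcal P^{\mm}}
\newcommand{\FP}{\mathcal{FP}^{\mm}}
\newcommand{\FR}{\mathcal{FP}^{\mathrm{reg}}}
\newcommand{\FL}{\mathcal{FP}^{\log}}
\newcommand{\Zodd}{\mathcal Z^{\mathrm{odd}}}
\newcommand{\zetam}{\zeta^{\mm}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\To}{\longrightarrow}

\begin{document}
\title{The small graphs principle for motivic Feynman periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define regularised motivic Feynman integrals and prove Brown's conjecture that the motivic periods of weight $\leq k$ of a graph are generated by regularised periods of its small minors. Minors with at most $k$ edges suffice, and this is optimal. For graphs without kinematics we determine all motivic periods of weight at most nine.
\end{abstract}
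\maketitle

\subsection{Some motivation}
A Feynman graph $G$ with $N_G$ edges gives rise to projective integrals
\begin{equation}\label{int}
\int_{\sigma_G}\omega\ ,\qquad \omega=\frac{P(\alpha_e)\,\Omega_G}{\Psi_G^A\,\Xi_G^B}\ ,
\end{equation}
where $\Psi_G,\Xi_G$ are the graph polynomials and $P$ is a polynomial. To every motic graph with generic kinematics, Brown \cite{Br} attaches an object $\mot_G$ in a category of realisations, with a Betti class. The resulting space $\FP(G)$ of motivic periods contains lifts of the convergent integrals \eqref{int}, and is a representation of the cosmic Galois group. Let $\FP_{Q,M}$ be the sum of these spaces over all graphs with $Q$ momenta and $M$ masses. Its elements of low weight constrain the Galois conjugates of amplitudes at every loop order. We keep the terminology of \cite{Br}. In particular, $\zetam(n)$ has weight $2n$.

Conjecture 1 of \cite{Br} makes two predictions:
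\begin{enumerate}
\item[(a)] the elements of $\FP(G)$ are regularised motivic integrals of shape \eqref{int};
\item[(b)] those of weight $\leq k$ lie in the algebra generated by the regularised motivic periods of the minors of $G$ with at most $k+1$ edges.
\end{enumerate}
Defining the regularisation was left as part of the problem. Brown proves a weaker form of (b), in which additional linear denominators are allowed \cite[Theorem 8.11]{Br}, and deduces that $W_k\FP_{Q,M}$ is finite-dimensional. He also shows that $W_2\FP_{0,0}=\Q$.

\subsection{Statement of results}
Part (a) holds with no regularisation at all. Call a graph \emph{$2$-connected} if any two distinct edges lie on a common cycle.

\begin{thm}\label{thmA}
If $G$ is $2$-connected, every de Rham class of $\mot_G$ is the class of a convergent integrand \eqref{int}. For any motic $G$, there is a $2$-connected graph $G'$ of the same type such that $\FP(G)\subset\FP(G')$.
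\end{thm}

In \S\ref{secreg} we attach a motivic period to every integral \eqref{int} which is at worst logarithmically divergent. The construction uses tangential base points determined by the graph polynomials. It is characterised by Stokes' formula and by agreement with the convergent theory. Let $\FR(G)$ be the finite-dimensional space of these regularised integrals. Our main theorem is (b), with one edge fewer than conjectured.

\begin{thm}\label{thmB}
Let $G$ be a motic graph with generic kinematics, and $k\geq1$. Then
$$W_k\FP(G)\ \subset\ \sum\ \FR(\gamma_1)\cdots\FR(\gamma_r)\ ,$$
where the sum is over the motic descendants $\gamma_1\otimes\cdots\otimes\gamma_r$ of $G$ (possibly $G$ itself) of degree $\sum_i(N_{\gamma_i}-1)\leq k-1$. In particular, each $\gamma_i$ is a minor of $G$ with at most $k$ edges.
\end{thm}

The bound cannot be lowered, and the regularisation cannot be removed.

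\begin{thm}\label{thmC}
$(i)$. For every $k\geq3$ there is a convergent motivic amplitude of weight $\leq k$ which is not in the algebra generated by the spaces $\FR(\gamma)$ and $\FP(\gamma)$, for all graphs $\gamma$ with fewer than $k$ edges.

$(ii)$. For every $N\geq3$ there is a graph $G$ of type $(0,2)$ with $N$ edges such that $W_2\FP(G)$ contains an element with period $\log(m_1^2/m_2^2)$, although all motivic periods of the strict descendants of $G$ are rational functions.
\end{thm}

Part $(ii)$ gives a negative answer to the question in \cite[Remark 8.4]{Br}.

The finiteness theorem needs neither convergence nor genericity. Fix real kinematics of type $(Q,M)$, and consider all graphs for which $\Xi_G$ has non-negative coefficients. In \S\ref{secfinite} we define a Galois-stable space $\FL_{Q,M}$, whose periods include all Laurent coefficients of the integrals \eqref{int} in dimensional or analytic regularisation. For generic kinematics it contains $\FP_{Q,M}$.

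\begin{thm}\label{thmD}
The space $W_k\FL_{Q,M}$ is finite-dimensional for every $k$.
\end{thm}

Finally, we apply the method to graphs with no masses or momenta.

\begin{thm}\label{thmE}
We have $W_9\FP_{0,0}=\Q\oplus\Q\,\zetam(3)$. The motivic amplitude of the wheel with three spokes is $6\,\zetam(3)$.
\end{thm}

This was predicted up to weight seven in \cite[\S9.5]{Br}. It follows that neither $\zetam(2)$ nor $\zetam(4)$ is a Galois conjugate of any motivic period of type $(0,0)$. The case of $\zetam(2)$ is the motivic form of a conjecture of Panzer and Schnetz \cite[Conjecture 1.2]{PS}. Their coaction conjecture also follows for all conjugates of weight $\leq9$, since $1$ and $6\,\zetam(3)$ are amplitudes in $\phi^4$ theory. We make no claim about the corresponding transcendence statements for numerical periods.

\subsection{Logarithms and face maps}
The obstacle to (b) in \cite{Br} is that the varieties underlying $\mot_G$ are not affine. Their open toric strata, however, are. We take cohomology with coefficients in polynomials in the logarithms of the coordinates. This kills the cohomology of the circles around the boundary divisors, and only the open strata remain visible. The outcome is an exact sequence (theorem \ref{thmexact}) which identifies the cokernel of the face maps.

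\subsection{Contents}
In \S\ref{sectoric} we set up the toric geometry and prove theorem \ref{thmA}. The exact sequence and theorem \ref{thmD} are in \S\ref{secweights}. Theorems \ref{thmB}, \ref{thmC} and \ref{thmE} are proved in \S\ref{secreg}, \S\ref{secbanana} and \S\ref{secconstant} respectively.

\subsection{Relation to other work}
\begin{itemize}
\item \emph{Toric geometry.} For its use in Feynman integrals, see \cite{BFP,Sc}. Theorem \ref{thmA} is an application of standard toric vanishing theorems. Whether global forms suffice was raised as a question in \cite{PS,Ta}.
\item \emph{Logarithmic coefficients.} These are suggested in \cite[\S10.3]{Br}, and motivic Laurent expansions are studied in \cite{BD}. The Galois-stability of dimensionally regularised integrals has been announced by Brown, Dupont, Fres\'an and Tapu\v skovi\'c \cite{BDFT}; the new point in theorem \ref{thmD} is finiteness. The local acyclicity of the logarithm sheaf is familiar from \cite{Be}.
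\item \emph{Regularisation.} Our restriction maps are modelled on the regularised pull-backs of Dupont, Panzer and Pym \cite{DPP1,DPP2}, which extend Deligne's tangential base points. Measuring the scale of a subgraph by its graph polynomial is in the spirit of \cite{BK}.
\item \emph{Special graphs.} Mounoud \cite{Mo} proves a small graphs theorem for one-loop motives in momentum space. Subdivision of edges is treated motivically in \cite{Ta}.
\item \emph{Zeta values.} Absorbing even zeta values into a normalisation is an idea from the theory of massless propagators \cite{CKT,BC}. In the direction opposite to theorem \ref{thmE}, Portner \cite{Po} shows that all single-valued multiple zeta values are Feynman periods.
\end{itemize}

\section{Toric varieties and logarithmic coefficients}\label{sectoric}
Most of our constructions apply to any Laurent polynomial with positive coefficients, and we present them in this generality.

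\subsection{Reminders on motivic periods}\label{secrem}
Let $\K$ be the function field of a smooth geometrically connected variety $S$ over $\Q$. Fix an embedding $\K\subset\R$, that is, a real point $s$ of $S$ which is generic over $\Q$. Let $\HH$ be the limit of the categories $\HH(S')$ of \cite{BrN} over the dense open $S'\subset S$. Let $\Pe$ be its $\K$-algebra of motivic periods, with Betti fibre at $s$. For generic kinematics we take $\K=k_{Q,M}$ and $s\in U^{\mathrm{gen}}_{Q,M}$, so that $\Pe$ contains $\FP_{Q,M}$.

For an object $V$ with a chosen Betti class $\sigma$, we write $v\in V$ for $v\in V_{dR}$, and
$$\Pi(v)=[V,\sigma,v]^{\mm}\ .$$
The map $\Pi$ is Galois-equivariant, and hence strict for the weight filtration $W$ and the Hodge filtration $\Fil$. A morphism is \emph{framed} if it respects the Betti classes. Framed morphisms commute with $\Pi$.

The cohomology groups below, of varieties over $\K$, are objects of $\HH$ after spreading out, and the maps in their long exact sequences are morphisms. For non-constant coefficients this follows from the theory of mixed Hodge modules over a subfield of $\C$ \cite{Sa1,Sa2}. Exactness can be checked on Betti fibres.

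We shall use the following facts \cite{De}. If $X$ is smooth of dimension $n$, then $H^i(X)$ has weights $\geq i$ and Hodge types $(p,q)$ with $p,q\leq n$. The subspace $W_iH^i(X)$ comes from any smooth compactification, and $\Fil^nH^n(X)$ is the space of regular $n$-forms with logarithmic poles at infinity.

\subsection{Positive pairs}
A \emph{positive pair} $(T,f)$ consists of a split torus $T$ over $\K$, of dimension $n$, and a non-zero Laurent polynomial $f$ on $T$ with non-negative coefficients. Let $T^\vee$ be the character lattice and $\Delta$ the Newton polytope of $f$. Put $U=T\backslash V(f)$, and let $\sigma\cong\R_{>0}^n$ be the positive part of $T(\R)$, with an orientation.

A \emph{model} is a smooth projective toric variety $\overline X\supset T$ whose fan refines the normal fan of $\Delta$. Then $f$ is a section of the nef line bundle $L$ attached to $\Delta$. Let $X\subset\overline X$ be the locus where this section is non-zero, and write
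$$j:U\hookrightarrow X\ ,\qquad D=\partial X=X\backslash U\ .$$
The closure $\overline\sigma$ of $\sigma$ is a compact manifold with corners. Its faces $F$ correspond to the torus orbits $T_F$. On $T_F$, the section $f$ restricts to a non-empty sum $f_F$ of its terms, up to a monomial. Therefore $\overline\sigma\subset X(\R)$, and $(T_F,f_F)$ is a positive pair with the orbit closure as a model. We denote its associated objects by $U_F,X_F,j_F$.

\begin{lem}\label{lemvan}
For $q>0$ we have $H^q(X,\Omega^p(\log D))=0$. If $\dim\Delta=n$, then also $H^q(X,\Omega^p(\log D)(-D))=0$.
\end{lem}
\begin{proof}
The sheaf $\Omega^p(\log D)$ is free, and $\Or(-D)\cong\Omega^n$. For a coherent sheaf $\mathcal F$ on $\overline X$, we have $H^q(X,\mathcal F)=\varinjlim_mH^q(\overline X,\mathcal F\otimes L^m)$. A nef line bundle on $\overline X$ has no higher cohomology. If its polytope has dimension $n$, neither does its tensor product with $\Omega^n$ \cite[Theorems 9.2.3, 9.2.7, and Serre duality]{CLS}.
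\end{proof}

\subsection{Logarithms}
A \emph{space of logarithms} is a finite-dimensional $\Q$-vector space $\Lambda$ with a linear map $\ell\mapsto g_\ell$ to $\Or(U)^\times\otimes\Q$. It is \emph{full} if the image contains $T^\vee$. It defines a Kummer variation $0\to\Q\to\LL^1\to\Lambda(-1)\to0$ on $U$. Put
$$\LL^i=\Sym^i\LL^1\ ,\qquad \LL=\LL_\Lambda=\varinjlim_i\LL^i\ .$$
The de Rham realisation of $\LL$ is $\Or_U\otimes\Sym\,\Lambda$, with $d\ell=d\log g_\ell$, and with $\Sym^i\Lambda$ in Hodge type $(i,i)$. Its Betti realisation consists of the polynomials in the horizontal sections $(\ell-\log g_\ell)/2\pi i$. Functors are always applied to $\LL^i$ before taking the limit.

\begin{defn}
Let $\MM_\Lambda=H^n(X,j_!\LL_\Lambda)$, an ind-object of $\HH$. Its Betti class is given by $\overline\sigma$ and the map $\LL|_\sigma\to\Q$ which substitutes $\log|g_\ell|$ for $\ell$.
\end{defn}

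Thus $\MM_0=H^n(X,D)$, and a map of spaces of logarithms induces a framed morphism. Any two models have a common refinement, so $\MM_\Lambda$ is independent of the model by proper base change. Consider the complex
$$\cA=\Omega^\bullet_X(\log D)\otimes\Sym\,\Lambda\ .$$
It computes $Rj_*\LL$, and $\cA(-D)$ computes $j_!\LL$, as one sees by filtering by the degree in $\Lambda$. A regular $n$-form $\omega$ on $X$ therefore gives classes $[\ell_1\cdots\ell_i\,\omega]\in\MM_\Lambda$. Their periods are the convergent integrals $\int_\sigma\log|g_{\ell_1}|\cdots\log|g_{\ell_i}|\,\omega$.

\begin{lem}[Change of variables]\label{lemchange}
Let $(T,f)$, $(T',f')$ be positive pairs with $\dim\Delta=n$. Let $\phi:U'\to U$ be a morphism which restricts to an oriented homeomorphism $\sigma'\to\sigma$. Then $\phi$ induces a framed morphism $\MM_\Lambda\to\MM'_{\phi^*\Lambda}$.
\end{lem}
\begin{proof}
Let $X_\Delta$ be the locus $f\neq0$ in the projective toric variety of $\Delta$. It is affine. The map $X\to X_\Delta$ is proper and an isomorphism over $U$, so $\MM_\Lambda=H^n(X_\Delta,j_!\LL)$.

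A regular function on $X_\Delta$ is bounded on $\sigma$, so its pull-back is bounded on $\sigma'$. It has no pole along $D'$, because $\partial\overline{\sigma}{}'$ is Zariski-dense in $D'$. Hence $\phi$ extends to $X'\to X_\Delta$. Since $\sigma'\to\sigma$ is a homeomorphism and $\sigma$ is closed in $U(\C)$, the extension maps $\partial\overline{\sigma}{}'$, and therefore $D'$, outside $U$. Now pull back along this map of pairs.
\end{proof}

\subsection{Graphs}\label{secgraphs}
Let $G$ be motic with generic kinematics. Take $T=\GG_m^{E_G}/\GG_m$, and let $f$ be $\Psi_G\Xi_G$, or $\Psi_G$ if there are no kinematics, divided by a monomial. The blow-up $P^G$ is toric, and is a model because the strict transform of $V(f)$ avoids its fixed points \cite[Theorem 6.7]{Br}. We have $\MM_0=\mot_G$ and $\FP(G)=\Pi(\mot_G)$.

Let $\Theta_G$ be $\Xi_G$ if $G$ has non-trivial kinematics, and $\Psi_G$ otherwise. Its degree $d_G$ is positive. Let $V_G\subset\Pro^{N_G-1}$ be the complement of the graph hypersurfaces. We need the following facts from \cite[\S2, Theorems 6.5 and 11.4]{Br}.
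\begin{enumerate}
\item[(G1)] The boundary divisors are $D_\gamma=P^\gamma\times P^{G/\gamma}$, for $\emptyset\neq\gamma\subsetneq G$ motic, and $D_e=P^{G/e}$, for each non-motic edge $e$. These identifications respect the graph hypersurfaces. Thus a face $F$ is a product, indexed by a descendant $\gamma_1\otimes\cdots\otimes\gamma_r$ of degree $\dim F$.
\item[(G2)] We have $X\backslash\bigcup_\gamma D_\gamma=V_G$ and $V_G\cap D_e=V_{G/e}$. The complement in $X\cap D_\gamma$ of the other $D_{\gamma'}$ is $V_\gamma\times V_{G/\gamma}$.
\item[(G3)] The leading term of $\Theta_G$ is $\Theta_\gamma\Theta_{G/\gamma}$ along $D_\gamma$, and $\Theta_{G/e}$ along $D_e$.
\end{enumerate}

\begin{proof}[Proof of theorem \ref{thmA}]
If two edges lie on a common cycle, there are two spanning trees which differ by exchanging them. So $\dim\Delta=N_G-1$ when $G$ is $2$-connected. By lemma \ref{lemvan}, $(\mot_G)_{dR}$ is then a quotient of $\Gamma(X,\Omega^n)$. A form in this space is regular on $V_G$, and so has shape \eqref{int}. Its integral converges since $\overline\sigma$ is compact.

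For general $G$, subdivide each tadpole by a new massless edge, to obtain $G_1$. Then join every pair of vertices by two new massless edges, to obtain a $2$-connected graph $G'$. The graph $G_1$ is a motic, mass-momentum spanning subgraph of $G'$, and $G$ is a contraction of $G_1$. Since $1\in\FP(G'/G_1)$, the face relations \cite[Theorem 7.8]{Br} give $\FP(G)\subset\FP(G_1)\subset\FP(G')$.
\end{proof}

\section{Weights and stability}\label{secweights}
We show that, for a full space of logarithms, everything of low weight comes from faces of low dimension.

\subsection{Face maps}
For a face $F$, let $\Lambda_F\subset\Lambda$ be the common kernel of the valuations along the divisors containing $X_F$. By restriction it is a space of logarithms on $U_F$, which is full if $\Lambda$ is.

Suppose that $F$ is a facet. Then $\LL_{\Lambda_F}$ extends to a variation on $U\cup U_F$. The extension by zero of this variation to $X$ is an extension of $j_{F!}\LL_{\Lambda_F}$ by $j_!\LL_{\Lambda_F}$. The connecting map, followed by $\Lambda_F\subset\Lambda$, defines the \emph{face map}
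$$i_F:\MM_{\Lambda_F}=H^{n-1}(X_F,j_{F!}\LL_{\Lambda_F})\To\MM_\Lambda\ .$$
Its transpose takes the part of the boundary of a chain which lies in $X_F$. So it is framed, if $F$ has the boundary orientation.

\begin{thm}\label{thmexact}
Let $\Lambda$ be full. Then $H^q(X,j_!\LL)=0$ for $q>n$, and the sequence
\begin{equation}\label{exact}
\bigoplus_{\dim F=n-1}\MM_{\Lambda_F}\To\MM_\Lambda\To H^n(U,\LL)\To0
\end{equation}
is exact.
\end{thm}
\begin{proof}
Let $F$ have codimension $c$. Near a point of $U_F$, the space $U$ is a product of $c$ punctured discs and a polydisc. Up to sign, the logarithms of the local monodromies are the derivations of $\Sym\,\Lambda$ defined by the $c$ valuations $\Lambda\to\Q$. These valuations are linearly independent since $\Lambda$ is full. The local cohomology is computed by their Koszul complex, which is a polynomial de Rham complex in $c$ variables over $\Sym\,\Lambda_F$. Hence
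\begin{equation}\label{local}
R^qj_*\LL=0\quad(q>0)\ ,\qquad (j_*\LL)|_{U_F}=\LL_{\Lambda_F}\ .
\end{equation}
Put $\cG=j_*\LL/j_!\LL$. We obtain a long exact sequence
\begin{equation}\label{les}
H^{q-1}(U,\LL)\to H^{q-1}(D,\cG)\to H^q(X,j_!\LL)\to H^q(U,\LL)\to H^q(D,\cG)\ .
\end{equation}

We argue by induction on $n$, the case $n=0$ being trivial. The sheaf $\cG$ contains the direct sum of the $j_{F!}\LL_{\Lambda_F}$ over all facets. The quotient is an iterated extension of the same sheaves for $\dim F\leq n-2$. By induction, the quotient has no cohomology in degrees $\geq n-1$, and the subsheaf has none in degrees $\geq n$. Thus $H^q(D,\cG)=0$ for $q\geq n$, and
\begin{equation}\label{onto}
\bigoplus_{\dim F=n-1}\MM_{\Lambda_F}\To H^{n-1}(D,\cG)\quad\hbox{is surjective.}
\end{equation}
Finally, $H^q(U,\LL)=0$ for $q>n$ because $U$ is affine.
\end{proof}

By the vanishing statement and the K\"unneth formula, a product of positive pairs with full spaces of logarithms satisfies $\MM_{\Lambda_1\oplus\Lambda_2}=\MM_{\Lambda_1}\otimes\MM_{\Lambda_2}$.

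\subsection{Weights}
Let $n\geq1$. The restriction $H^n(\Pro^n)\to H^n(U)$ factors through $H^n(\A^n)=0$. The Hodge types of $H^n(U)$ therefore satisfy
\begin{equation}\label{types}
p+q\geq n+1\ ,\qquad 1\leq p,q\leq n\ .
\end{equation}
Those of $H^n(U,\LL)$ are among the types of $H^n(U)(-i)$, for $i\geq0$.

\begin{cor}\label{corsmall}
Let $\Lambda$ be full and $k\geq1$.

$(i)$. The object $W_k\MM_\Lambda$ has finite rank. It is the sum of the images of the $W_k\MM_{\Lambda_F}$, for $\dim F\leq k-1$, under iterated face maps.

$(ii)$. Every Hodge type $(p,q)\neq(0,0)$ of $\MM_\Lambda$ satisfies $p,q\geq1$ and $|p-q|\leq\max(n-1,0)$.
\end{cor}
\begin{proof}
The cohomology of $j_!(\LL/\LL^i)$ has weights $>2i$, which gives finiteness. If $n\geq k$, then $W_kH^n(U,\LL)=0$. Both parts now follow from \eqref{exact} and \eqref{types} by induction on $n$.
\end{proof}

\subsection{Finiteness without genericity}\label{secfinite}
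Let $\K\subset\R$ be as in \S\ref{secrem}. Fix values in $\K$ for $M$ non-zero masses and for the scalar products of $Q$ momenta with sum zero. Let $G$ be a connected graph of type $(Q,M)$ such that $\Xi_G$ has non-negative coefficients. Then $f=\Psi_G\Xi_G$ defines a positive pair, where $\Xi_G$ is omitted if it vanishes. Let $\Lambda$ be spanned by the formal monomials of degree zero in the $\alpha_e$, $\Psi_G$ and $\Xi_G$.

\begin{defn}
The space $\FL_{Q,M}$ is the sum of the $\Pi(\MM_\Lambda)$ over all such $G$.
\end{defn}

Disconnected graphs would give nothing new, since a one-vertex join of their components has the same polynomials. If $\dim\Delta=n$, the integral \eqref{int} continues meromorphically in the exponents of $\alpha_e,\Psi_G,\Xi_G$. Integration by parts writes it as a combination of convergent integrals, with coefficients rational in the exponents \cite{BFP}. So its Laurent coefficients at integer exponents, along any rational line not contained in its polar locus, are periods of elements of $\FL_{Q,M}$.

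\begin{proof}[Proof of theorem \ref{thmD}]
Let $F$ be a face of a model, with $\dim F\leq k-1$. Divide the leading terms of $\Psi_G$ and $\Xi_G$ along $F$ each by one of its own monomials. This gives Laurent polynomials $\psi,\xi$ on $T_F$. The triple $(T_F,\psi,\xi)$ determines $\MM_{\Lambda_F}$, and its Betti class up to sign. By corollary \ref{corsmall} it suffices to show that only finitely many triples occur, up to isomorphism.

The exponents of $\psi,\xi$ lie in $[-2,2]^{E_G}$, and span a $\Q$-vector space $R$ of dimension $r\leq k-1$. The projection to a suitable set of $r$ coordinates is injective on $R$. There are finitely many possibilities for the projected exponents. The same holds for the projection of $R\cap T_F^\vee$, which lies between the lattice they generate and $\Z^r$. Moreover, $R\cap T_F^\vee$ is a direct summand of $T_F^\vee$.

It remains to bound the coefficients. Those of $\psi$ equal $1$. A monomial of $\Xi_G$ divisible by $\alpha_e^2$ has coefficient $m_e^2$. Any other monomial $\mu$ comes from a spanning $2$-tree $T_1\cup T_2$. Its coefficient is $(q^{T_1})^2+\sum_{e\in c}m_e^2$, where $c$ is the set of massive edges joining $T_1$ to $T_2$. For distinct $e,e'\in c$, both $\mu\,\alpha_e/\alpha_{e'}$ and $\mu\,\alpha_{e'}/\alpha_e$ occur in $\Xi_G$. If $\mu$ is a leading monomial along $F$, then so are these two, and $\alpha_e/\alpha_{e'}\in T_F^\vee$. Hence $|c|\leq k$, and only finitely many coefficients occur.
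\end{proof}

\section{Regularised motivic Feynman integrals}\label{secreg}
We return to the setting of \S\ref{secgraphs}. The logarithms serve to construct the regularisation, and disappear from the final statement.

\subsection{Restriction to a facet}
Let $F$ be the face indexed by $\gamma_1\otimes\cdots\otimes\gamma_r$. Let $\Lambda(F)$ have a basis $\ell_e$, indexed by the edges of the $\gamma_i$, with
$$g_{\ell_e}=\alpha_e\,\Theta_{\gamma_i}^{-1/d_{\gamma_i}}\qquad\hbox{for }e\in\gamma_i\ .$$
This is a full space of logarithms on $U_F$. Write $\MM(F)$ and $\cA_F$ for the corresponding object and complex. Put $V_F=\prod_iV_{\gamma_i}$ and
$$\cB_F=\Omega^\bullet_{X_F}(\log(X_F\backslash V_F))\ \subset\ \cA_F\ .$$

\begin{lem}\label{lemres}
Let $F'$ be a facet of $F$. There is a unique homomorphism of sheaves of differential graded algebras $r:\cA_F\to\cA_{F'}$ which restricts functions, and sends $\ell_e$ to $\ell_e$ if $e$ is an edge of $F'$ and to $0$ otherwise. It maps $\cB_F$ to $\cB_{F'}$. It induces a map of spaces of logarithms $\Lambda(F)_{F'}\to\Lambda(F')$. The two composite maps to any face of codimension two agree.
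\end{lem}
\begin{proof}
The $d\ell_e$ generate $\Omega^1(\log\partial X_F)$ over $\Or$. This gives uniqueness and the last statement. For the rest we may assume that $F$ has a single factor $G$. Define
$$\rho=\Theta_\gamma^{1/d_\gamma}\,\Theta_{G/\gamma}^{-1/d_{G/\gamma}}\quad\hbox{for }D_\gamma\ ,\qquad\rho=\alpha_e\,\Theta_G^{-1/d_G}\quad\hbox{for }D_e\ .$$
This element of $\K(X)^\times\otimes\Q$ has valuation $v(\rho)=1$ along $X_{F'}$. By (G2) it has no other zeros or poles near $V_{F'}$. At the generic point of $X_{F'}$, write a logarithmic form as $\eta_0+d\log\rho\wedge\eta_1$ with $\eta_0,\eta_1$ regular, and send it to the pull-back of $\eta_0$. This is a well-defined homomorphism which commutes with $d$.

By (G3), the restriction of $g_\ell\,\rho^{-v(g_\ell)}$ to $U_{F'}$ is $g_{r(\ell)}$. Indeed, along $D_\gamma$, with $\theta=d_\gamma/d_G$, the leading term of $g_{\ell_e}$ is $g_{r(\ell_e)}\rho^{1-\theta}$ for $e\in\gamma$, and $g_{r(\ell_e)}\rho^{-\theta}$ otherwise. The case of $D_e$ is immediate. Therefore $d\ell\mapsto d\,r(\ell)$, so $r$ exists, and $g_{r(\ell)}$ is the restriction of $g_\ell$ whenever $v(g_\ell)=0$. Finally, a section of $\cB_F$ has poles only along $X_{F'}$ near $V_{F'}$. So its image is regular on $V_{F'}$.
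\end{proof}

Thus $r$ sets the logarithm of the scale $\rho$ to zero, as for a tangential base point.

\subsection{The regularised integral}
Form the total complex
$$\cC_F=\bigoplus_{F'\subset F}\cA_{F'}[\dim F']\ ,$$
with differentials $d$ and $\pm r$, and let $C_F$ be its complex of global sections. It lies in degrees $\leq0$. The signs come from the orientations, so that $H^0(C_F)$ is spanned by the top-degree forms on all faces, modulo the \emph{Stokes relations}
$$d\eta=\sum_{F''}r_{F''}(\eta)\ ,\qquad\eta\in\Gamma(\cA_{F'}^{\dim F'-1})\ .$$
Here $F''$ runs over the facets of $F'$, with the boundary orientation. The terms of $\cC_F$ are acyclic by lemma \ref{lemvan}, and $\cA_F(-\partial X_F)[\dim F]$ is a subcomplex. This gives a $\K$-linear map
$$\iota:\MM(F)\To H^0(C_F)\ .$$

\begin{thm}\label{thmreg}
There is a unique family of $\K$-linear maps $\Reg:H^0(C_F)\to\Pe$, compatible with inclusions of faces, such that $\Reg\circ\iota=\Pi$. It is multiplicative on products of faces. Its image is $\sum_{F'\subset F}\Pi(\MM(F'))$.
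\end{thm}
\begin{proof}
We use induction on $n=\dim F$. If $n=0$, then $\iota$ is an isomorphism. Otherwise let $\partial C\subset C_F$ be the subcomplex of strict faces. Every generator and relation of $H^0(\partial C)$ belongs to a single strict face and its boundary. So $\Reg$ is already defined on $H^0(\partial C)$.

Extend scalars to $\C$, and let $\LL=\LL_{\Lambda(F)}$. By \eqref{local}, the inclusion of horizontal sections $j_*\LL\to\cA_F^{\mathrm{an}}$ is a quasi-isomorphism. The maps $r$ kill $j_!\LL$, so this inclusion extends to a map of complexes $[j_*\LL\to\cG]\to\cC_F^{\mathrm{an}}[-n]$. Using \eqref{les}, we obtain a commutative diagram with exact rows
$$\begin{array}{cccccccc}
H^{n-1}(U_F,\LL)&\to&H^{n-1}(\cG)&\to&\MM(F)&\to&H^n(U_F,\LL)&\to0\\
\|&&\downarrow&&\downarrow{\scriptstyle\iota}&&\|&\\
H^{n-1}(U_F,\LL)&\to&H^0(\partial C)&\to&H^0(C_F)&\to&H^n(U_F,\LL)&\to0
\end{array}$$
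Since the outer maps are isomorphisms, the middle square is a pushout.

By \eqref{onto}, $H^{n-1}(\cG)$ is spanned by the classes $w\in\MM_{\Lambda(F)_{F'}}$, for facets $F'$. On horizontal sections, $r$ is the restriction followed by $\Lambda(F)_{F'}\to\Lambda(F')$. The latter induces a framed morphism $r_*:\MM_{\Lambda(F)_{F'}}\to\MM(F')$. Thus $H^0(C_F)$ is the quotient of $\MM(F)\oplus H^0(\partial C)$ by the relations
$$i_{F'}(w)=\iota(r_*w)\ .$$
All maps in this presentation are defined over $\K$, so it holds over $\K$. Since $i_{F'}$ and $r_*$ are framed, $\Pi(i_{F'}w)=\Pi(w)=\Reg\,\iota(r_*w)$. This proves existence, uniqueness and the description of the image.

On a product of faces, both $C_F$ and $\MM(F)$ are tensor products. Multiplicativity therefore follows from uniqueness.
\end{proof}

When $F$ is the whole polytope of $G$, the global sections of $\cB_F$ in top degree are the forms \eqref{int} with at most simple poles along the $D_\gamma$. These are the integrands which are at worst logarithmically divergent.

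\begin{defn}
The \emph{regularised motivic integral} of such a form $\omega$ is $\Reg(\omega)$. The space of these is $\FR(G)$.
\end{defn}

If $\omega$ is convergent, then $\Reg(\omega)$ is the motivic integral $I^{\mm}_G(\omega)$ of \cite{Br}.

\begin{example}
Let $G$ consist of two massive tadpoles, so that $\Psi_G=\alpha_1\alpha_2$ and $\Xi_G=\Psi_G\,(m_1^2\alpha_1+m_2^2\alpha_2)$. With $x=\alpha_1/\alpha_2$, the divergent form $\pm\Omega_G/\Psi_G$ is $dx/x=d(\ell_1-\ell_2)$. The regularised values of $\ell_1-\ell_2$ at $x=0$ and $x=\infty$ are $\log^{\mm}m_2$ and $-\log^{\mm}m_1$. Hence $\Reg(dx/x)=-\log^{\mm}(m_1m_2)$.
\end{example}

\subsection{Proof of the small graphs principle}

\begin{lem}\label{lemB}
The sheaves $\cB_F^p$ are acyclic. Hence $\Gamma(\cB_F)$ computes $H_{dR}^\bullet(V_F)$.
\end{lem}
\begin{proof}
By the K\"unneth formula we may assume that $F$ has a single factor $G$. On $P^G$, let $\mathcal E=\bigcup_\gamma D_\gamma$. For a set $I$ of non-motic edges, put $D_I=\bigcap_{e\in I}D_e$. Residues give a resolution
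$$0\to\Omega^p(\log\mathcal E)\to\Omega^p(\log)\to\bigoplus_{|I|=1}\Omega^{p-1}_{D_I}(\log)\to\bigoplus_{|I|=2}\Omega^{p-2}_{D_I}(\log)\to\cdots$$
where $(\log)$ allows poles along the whole toric boundary. Tensor it with $L^m$, for $m\geq1$. Every term after the first is then a sum of nef line bundles on toric varieties, and is acyclic. So it suffices to show that their global sections form a complex with no higher cohomology, and to let $m\to\infty$.

This complex is a direct sum over the monomials $\alpha^a$ with $a\in m\Delta$, where $\Delta$ is the Newton polytope of the homogeneous polynomial $f$. The section $\alpha^a$ vanishes along $D_e$ if and only if $a_e>0$. The set $J=\{e:a_e=0\}$ contains no non-empty motic subgraph $\gamma$, because $f$ vanishes when all variables of $\gamma$ do. Hence $D_J\neq\emptyset$. The summand indexed by $a$ is
$$\bigoplus_{I\subset J}\ {\textstyle\bigwedge^{p-|I|}}\,T_I^\vee\otimes\K\ ,$$
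where $T_I$ is the torus of $D_I$. Summed over $p$, this is the tensor product of an exterior algebra with $|J|$ copies of the two-term complex given by the surjective residue map $\K\oplus\K\,d\log\alpha_e\to\K$. It has no higher cohomology.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmB}]
By lemma \ref{lemres}, the sum $\cB=\bigoplus_F\cB_F[\dim F]$ over all faces of the polytope of $G$ is a subcomplex of $\cC$. Let $B=\Gamma(\cB)$. By lemma \ref{lemB}, $H^0(B)$ is finite-dimensional, and hence so is $\FR(G)$. The inclusion $\Omega^\bullet(\log D)(-D)[n]\subset\cB$ gives a map $\mot_G\to H^0(B)$, whose composite with $\Reg$ is $\Pi$.

Let $B_{<k}\subset B$ be the subcomplex of faces of dimension $<k$. By multiplicativity, $\Reg$ maps $H^0(B_{<k})$ into the sum in the theorem. Since $W_k\FP(G)=\Pi(W_k\mot_G)$, it suffices to show that
\begin{equation}\label{zero}
W_k\mot_G\To H^0(B/B_{<k})
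\end{equation}
is zero. This can be checked over $\C$.

The complex $\cQ=\bigoplus_F\Q_{X_F}[\dim F]$ resolves $j_!\Q[n]$ and maps to $\cB^{\mathrm{an}}$. Thus \eqref{zero} factors through $W_kH^0(\cQ/\cQ_{<k})$. Consider the exact sequence of mixed Hodge structures
$$\bigoplus_{\dim F=k}H^k(X_F)\To H^0(\cQ/\cQ_{<k})\To H^0(\cQ/\cQ_{<k+1})\ .$$
The last term is an iterated extension of subquotients of $H^{\dim F}(X_F)$ with $\dim F>k$, and so has weights $>k$. The image of \eqref{zero} is therefore contained in the sum of the images of
$$W_kH^k(X_F)\To W_kH^k(V_F)\To H^0(B/B_{<k})\ ,\qquad\dim F=k\ .$$
But $V_F$ is a product of complements of non-empty hypersurfaces in projective spaces, apart from factors which are points. All hyperplane classes vanish on it, so $W_kH^k(V_F)=0$.
\end{proof}

\section{Examples: banana graphs}\label{secbanana}
Both parts of theorem \ref{thmC} are witnessed by graphs with two vertices joined by massive edges.

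\subsection{The bound is optimal}
Let $G$ have $k\geq3$ edges of mass $m$, and external momentum $q$. Put $n=k-1$. Its integrand in two dimensions is $\omega=\Omega_G/\Xi_G$. Consider the positive pair defined by
$$f=\frac{\Xi_G}{\alpha_1\cdots\alpha_k}=q^2+m^2\Big(\sum_e\alpha_e\Big)\Big(\sum_e\alpha_e^{-1}\Big)\ ,$$
with model $\overline X=P^G$. Its object $\MM_0$ has a framed map to $\mot_G$. The function $f$ has a simple pole along every boundary divisor. So $Y=\overline X\backslash X$ is anticanonical, and $H^0(\overline X,\Omega^n(Y))=\K\omega$.

We claim that $Y$ has rational singularities. It is smooth in the torus, since $q^2/m^2$ is generic. Up to permuting the edges, a chart of $\overline X$ has coordinates $\beta_i=\alpha_i/\alpha_{i+1}$. In it, $Y$ has the equation
$$q^2\beta_1\cdots\beta_n+m^2uv=0\ ,\qquad u=\sum_e\alpha_e/\alpha_k\ ,\quad v=\sum_e\alpha_1/\alpha_e\ .$$
On the orbit where exactly the $\beta_i$ with $i\in I\neq\emptyset$ vanish, $u$ and $v$ involve disjoint sets of variables and define smooth hypersurfaces. So $Y$ is locally either smooth, or the product of a smooth variety and the normal toric variety $uv=\prod_{i\in I}\beta_i$. This proves the claim.

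The canonical sheaf of $Y$ is trivial, so a resolution of $Y$ carries a non-zero holomorphic $(n-1)$-form. Its Gysin image in $H^{n+1}_Y(\overline X)$ has type $(n,1)$. This image is non-zero, as one sees by restricting to the smooth locus of $Y$. Since $H^{n+1}(\overline X)$ is of Tate type and $n\geq2$, the type $(n,1)$ occurs in $H^n(X)$. Since $\dim D<n$, we have
$$\Fil^n\MM_0=\Fil^nH^n(X)\subset\K\omega\ .$$
Therefore $[\omega]$ spans $\Fil^n\MM_0$ and lies in $W_k$. Its period is non-zero, by positivity. So $I^{\mm}_G(\omega)$ has weight $\leq k$, and generates a representation in which the type $(k-1,1)$ occurs.

By theorem \ref{thmreg}, the algebra in theorem \ref{thmC} $(i)$ is contained in the Galois-stable algebra generated by the $\Pi(\MM(F))$ with $\dim F\leq k-2$. By corollary \ref{corsmall} $(ii)$, each Hodge type of this algebra is a sum of types $(p,q)$ with $p,q\geq1$ and $|p-q|\leq k-3$. No such sum equals $(k-1,1)$. This proves $(i)$.

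\subsection{Regularisation is necessary}
Now let $G$ have $N\geq3$ edges and no external momenta. Give edge $1$ the mass $m_1$, and all others the mass $m_2$.

Every factor of a strict descendant is a massless banana or a bouquet of tadpoles. In suitable torus coordinates $x_1,\ldots,x_a$, its polynomial $f$ is constant, or is $c_0+c_1x_1+\cdots+c_ax_a$ with all $c_i\neq0$. Using $\Pro^a$ as a model, we find $\MM_0=\Q(0)$ in both cases. So the motivic periods of all strict descendants lie in $\K$.

Let $x=\alpha_1/\alpha_2$, and $\Lambda=\Q\ell$ with $g_\ell=x$. There is an exact sequence
\begin{equation}\label{kummer}
\mot_G\To H^{N-1}(X,j_!\LL^1)\To\mot_G(-1)\ .
\end{equation}
Choose two one-dimensional faces with coordinate $x$. For $F$, the non-trivial factor is the massless subgraph $\{1,2\}$. For $F'$, it is the bouquet of the two massive tadpoles $1,2$; this is reached by contracting edge $3$ and splitting off the other tadpoles. The zeros of $f_F$ and $f_{F'}$ are those of $1+x$ and $1+cx$, where $c=m_1^2/m_2^2$. The forms
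$$\ell\ d\Big(\frac{x}{1+x}\Big)\quad\hbox{on }F\ ,\qquad\ell\ d\Big(\frac{cx}{1+cx}\Big)\quad\hbox{on }F'$$
define classes of weight $\leq2$. Their periods, from $x=0$ to $\infty$, are $0$ and $-\log c$.

Let $w,w'$ be their images in the middle of \eqref{kummer} under iterated face maps. The second map in \eqref{kummer} removes the factor $\ell$. So it sends $w$ and $w'$ to twists of classes in $W_0\mot_G$ with period $1$. These classes are equal, since $W_0\mot_G=\Q(0)$ \cite[Lemma 8.1]{Br}. Hence $w-w'$ lifts to $W_2\mot_G$. Its period is $\log c$, which proves $(ii)$.

\begin{rem}
Part $(ii)$ concerns descendants, as do theorem \ref{thmB} and \cite[Remark 8.4]{Br}. It says nothing about minors formed by deleting some massive edges while keeping the other masses.
\end{rem}

\section{The constant cosmic Galois group in low weights}\label{secconstant}
In this section $\K=\Q$, and graphs have no kinematics and need not be motic. Logarithmic periods of small graphs do involve even zeta values. We remove them by a normalisation which is compatible with face maps and does not affect $\mot_G$.

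\subsection{Normalised periods}
Take $f=\Psi_G$ and $\Lambda=T^\vee\otimes\Q$, and write $\NN_G=\MM_\Lambda$. As a model we use the blow-up of $\Pro^{N_G-1}$ along all coordinate subspaces. Its facets are indexed by all subsets $\emptyset\neq\gamma\subsetneq E_G$, and the leading term of $\Psi_G$ along a facet is $\Psi_\gamma\Psi_{G/\gamma}$. The sequence \eqref{exact} becomes
\begin{equation}\label{exactG}
\bigoplus_\gamma\NN_\gamma\otimes\NN_{G/\gamma}\To\NN_G\To H^n(U,\LL)\To0\ ,\qquad n=N_G-1\ .
\end{equation}

A linear form on $\Lambda$ defines a derivation of $\Sym\,\Lambda$, and hence a morphism $\LL\to\LL(-1)$. It acts locally nilpotently on de Rham classes, and commutes with face maps. Let $\varepsilon_e$ be the linear form giving the exponent of $\alpha_e$. For a series $\Phi=\sum c_\nu\varepsilon^\nu$ with $c_\nu\in\Pe$, write $\Pi(\Phi v)=\sum c_\nu\Pi(\varepsilon^\nu v)$.

\begin{defn}
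The \emph{normalised period} of $v\in\NN_G$ is
$$\widehat\Pi(v)=\Pi\Big(\prod_{e\in E_G}\kappa(\varepsilon_e)\,v\Big)\ ,\qquad\hbox{where}\quad\kappa(x)=\exp\Big(-\sum_{i\geq1}\zetam(2i)\frac{x^{2i}}{2i}\Big)\ .$$
\end{defn}

On the image of $\NN_\gamma\otimes\NN_{G/\gamma}$, it is the product of the normalised periods of the two factors. On the image of $\mot_G$, which is killed by every $\varepsilon_e$, it equals $\Pi$. Put
$$\Zodd=\Q[\zetam(3),\zetam(5),\ldots]\ .$$

\subsection{Series and parallel edges}
Let $\NN_\beta$ be the object $\MM_\Lambda$ for $X=\A^1$, $D=\{0,1\}$ and $\sigma=(0,1)$, with $\Lambda$ spanned by the logarithms $\ell_0,\ell_1$ of $t$ and $1-t$. It comes from the positive pair $f=1+u$, where $u=t/(1-t)$. Put $x=\partial/\partial\ell_0$ and $y=\partial/\partial\ell_1$. The next lemma rests on the motivic expansion of the beta function, for which see also \cite{BD}.

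\begin{lem}\label{lembeta}
For all $v\in\NN_\beta$, we have $\Pi\big(\kappa(x)\kappa(y)\kappa(x+y)^{-1}v\big)\in\Zodd$.
\end{lem}
\begin{proof}
The cohomology of $(\A^1,\{0,1\})$ is $\Q(0)$, spanned by $dt$. So $\NN_\beta$ is mixed Tate, and $b(p)=[(1+x+y)p\,dt]$ is an isomorphism from $\Q[\ell_0,\ell_1]$ to its de Rham realisation. Let $p$ be homogeneous of degree $i$. Then $b(p)\in W_{2i}$. The identity
$$(1+x+y)p\,dt-yp\,\frac{dt}{1-t}=d(tp)$$
is a \v Cech cocycle representing $b(p)$, for the cover of $\Pro^1$ by $\A^1$ and $\Pro^1\backslash\{0,1\}$. Its one-forms have at most logarithmic poles on their respective charts and degree $\geq i-1$ in $\Lambda$, while $tp$ has degree $i$. Thus $b(p)\in\Fil^i\cap W_{2i}$, that is, $b(p)$ is homogeneous of weight $2i$.

Define $\beta\in\Pe[[x,y]]$ by $\Pi(b(p))=(\beta p)(0)$. Its coefficients in degree $i$ are homogeneous of weight $2i$, and its period is $\Gamma(1+x)\Gamma(1+y)/\Gamma(1+x+y)$. A rational point of the unipotent radical of the mixed Tate Galois group acts on $\Q[\ell_0,\ell_1]$ and commutes with $x,y$. It therefore acts through a series in $\Q[[x,y]]$, and multiplies $\beta$ by that series. So the coefficients of $\log\beta$ are homogeneous and \emph{primitive}: the unipotent radical changes them by constants. The same is true of $\zetam(i)$.

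A primitive homogeneous element $\xi$ of positive weight with period zero must vanish. Otherwise $1$ and $\xi$ span the motivic periods of an extension of $\Q(-i)$ by $\Q(0)$. The line $\Q\xi\subset\Fil^i$ corresponds, under the comparison isomorphism, to the kernel of the Betti class. These two lines define a subobject killed by the Betti class, so $\xi=0$ after all. The classical expansion of $\log\Gamma$ therefore lifts to
$$\log\beta=\sum_{i\geq2}\frac{(-1)^i\zetam(i)}{i}\big(x^i+y^i-(x+y)^i\big)\ .$$
Multiplying $\beta$ by $\kappa(x)\kappa(y)\kappa(x+y)^{-1}$ removes the terms with $i$ even.
\end{proof}

\begin{lem}\label{lemsp}
Let $G$ be $2$-connected, and obtained from $G'$ by subdividing or doubling an edge. Then $\widehat\Pi(W_k\NN_G)\subset\Zodd\cdot\widehat\Pi(W_k\NN_{G'})$ for all $k$.
\end{lem}
\begin{proof}
Suppose that the edge $g$ is replaced by $e,e'$. Substitute
$$\alpha_e=t^{\pm1}\alpha_g\ ,\qquad\alpha_{e'}=(1-t)^{\pm1}\alpha_g\ ,$$
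with the sign $+$ for subdivision and $-$ for doubling. Then $\Psi_G$ becomes $\Psi_{G'}$ or $\Psi_{G'}\,\alpha_g/(t(1-t))$, respectively. Lemma \ref{lemchange} gives a framed morphism $\NN_G\to\NN_{G'}\otimes\NN_\beta$. It maps $W_k\NN_G$ into $(W_k\NN_{G'})\otimes\NN_\beta$.

This morphism intertwines $\varepsilon_e$ with $\pm x$, and $\varepsilon_{e'}$ with $\pm y$, and their sum with $\varepsilon_g$. Since $\kappa$ is even, on its image the factor $\kappa(\varepsilon_e)\kappa(\varepsilon_{e'})$ becomes $\kappa(\varepsilon_g)\cdot\kappa(x)\kappa(y)\kappa(x+y)^{-1}$. Apply lemma \ref{lembeta}.
\end{proof}

\subsection{The remaining graphs}

\begin{prop}\label{propweight}
Let $G$ be a connected simple graph whose vertices have degree at least three. Then $W_9H^n(U)=0$, and hence $W_9H^n(U,\LL)=0$.
\end{prop}
\begin{proof}
For $N_G\geq10$ this follows from \eqref{types}. If $N_G\leq8$, then $G$ has at most five vertices, and is $K_4$ or the wheel with four spokes. This leaves three cases.

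Let $Y=T\backslash U$. There is an exact sequence
$$\Q(-n)=H^n(T)\To H^n(U)\To H_c^{n-1}(Y)^\vee(-n)\ .$$
Since $n\geq5$, it is enough to show that $H_c^{n-1}(Y)$ has weights $\leq2n-10$.

Recall that $\Psi_G$ is the determinant of the quadratic form $\sum_e\alpha_ez_e^2$ on the cycle space $Z\subset\Q^{E_G}$ \cite{BEK}. Consider the incidence variety
$$\widetilde Y=\{(\alpha,[z])\in T\times\Pro(Z):(\alpha_ez_e)_e\in Z^\perp\}\ .$$
The projection $\pi:\widetilde Y\to Y$ is proper and surjective, and its fibres are the projectivised kernels of the form. Stratify $\widetilde Y$ by the support $\gamma$ of $z$, and put $\delta=E_G\backslash\gamma$. A point of a stratum is determined by $z\in Z$ and $(\alpha_ez_e)_e\in Z^\perp$, both with support $\gamma$ and taken up to scale, and by a point of $\GG_m^\delta$. So a non-empty stratum is the complement of an affine hyperplane arrangement, of dimension
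$$s=\dim(Z\cap\Q^\gamma)+\dim(Z^\perp\cap\Q^\gamma)-2+|\delta|\ .$$
Its cohomology is generated by logarithmic one-forms, so its $H_c^i$ is pure of weight $2(i-s)$.

\emph{Nine edges.} We must exclude weight $7$ from $H_c^7(Y)$. The sheaf $R^q\pi_*\Q$ vanishes for $q$ odd. For $q=2i$, it is the constant sheaf $\Q(-i)$ on the locus of corank $>i$. By the Leray spectral sequence, the kernel of $H_c^7(Y)\to H_c^7(\widetilde Y)$ has weights $\leq6$. The target has only even weights.

\emph{The wheel with four spokes.} We must show that $H_c^6(Y)$ has weights $\leq4$. In the basis of four triangles, the matrix of the form has entries $a_{12}a_{23}\neq0$ and $a_{13}=0$ on $T$. So it has rank at least two. The variety of quadrics of corank one or two is locally smooth, or the product of a smooth variety and $\A^2/\pm1$. It is thus a rational homology manifold, and its constant sheaf is a direct summand of the direct image from its smooth incidence variety. By proper base change, $H_c^6(Y)\to H_c^6(\widetilde Y)$ is injective.

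It remains to check that $s\geq4$ for every non-empty stratum. The two dimensions in the formula for $s$ are at least $\max(1,4-|\delta|)$. Hence $s\geq4$, unless $|\delta|=3$ and both dimensions are $1$. In that case $\gamma$ is both a cycle of length five and a cut. This is impossible, since a cycle meets a cut in an even number of edges.

\emph{The graph $K_4$.} Here we show directly that $H_c^5(U)$ has weight $0$, so that $H^5(U)$ has weight $10$. The coordinate hyperplanes in $V_G$ give a spectral sequence
$$E_1^{p,q}=\bigoplus_{|I|=p}H_c^q(V_{G/I})\ \Longrightarrow\ H_c^{p+q}(U)\ ,$$
where $I$ runs over forests. In a basis of three triangles, the form is the generic symmetric $3\times3$ matrix $(a_{ij})$. We can arrange that $\pm a_{12}$ is any given $\alpha_e$. Consider the terms with $p+q=5$.

For $p=0$, adding a multiple of the second basis vector to the third preserves $\Psi_G$ and $a_{12}$, and translates $a_{13}/a_{12}$. So the open set $a_{12}\neq0$ of $V_G$, which contains $U$, is the product of $\A^1$ and a smooth affine fourfold. Its $H^5$ vanishes. Therefore
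\begin{equation}\label{K4zero}
H^5(V_G)\To H^5(U)\quad\hbox{is zero,}
\end{equation}
and dually $E_\infty^{0,5}=0$.

For $p=1$, the variety $V_{G/e}$ is given by $a_{11}a_{22}a_{33}-a_{11}a_{23}^2-a_{22}a_{13}^2\neq0$. According to the vanishing of $a_{11}$ and $a_{22}$, it is the union of $\A^2\times\GG_m^2$ and two copies of $\A^2\times\GG_m$. Its $H_c^4$ vanishes.

For $p=2$ and two adjacent edges, $V_{G/I}$ is the complement in $\A^3$ of a non-degenerate quadric cone, and $H_c^3=0$. For two opposite edges, $G/I$ is the banana with four edges. The four divisors $V_{G/I'}\subset V_{G/I}$ are disjoint. So the kernel of $H_c^3(V_{G/I})\to\bigoplus_{I'}H_c^3(V_{G/I'})$ is a quotient of the $H_c^3$ of their complement. In the variables $\alpha_e^{-1}$, this complement is a hyperplane arrangement complement of dimension three, whose $H_c^3$ has weight $0$. A spanning tree $I'$ contains at most one pair of opposite edges. Hence $E_2^{2,3}$ has weight $0$.

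For $p=3$, we have $V_{G/I}=\GG_m^2$, and $H_c^2$ has weight $0$.
\end{proof}

\subsection{Proof of theorem \ref{thmE}}
We show by induction on $N_G$ that
\begin{equation}\label{claim}
\widehat\Pi(W_9\NN_G)\subset\Zodd\ ,\qquad\hbox{and}\qquad\widehat\Pi(\NN_G)\subset\Zodd\quad\hbox{if }N_G\leq5\ .
\end{equation}
If $N_G=1$, then $\NN_G=\Q(0)$. Suppose that $N_G\geq2$, and discard isolated vertices.

If $G$ is not $2$-connected, then $\Psi_G$ is homogeneous in a non-empty strict subset of the variables. Hence $U=U'\times\GG_m$, and $\LL$ is an external product. Since $H^1(\GG_m,\LL)=0$, we have $H^n(U,\LL)=0$. Then \eqref{claim} follows from \eqref{exactG} and the multiplicativity of $\widehat\Pi$.

If $G$ is $2$-connected and has a double edge or a vertex of degree two, we use lemma \ref{lemsp}. In the remaining case $N_G\geq6$, and we use proposition \ref{propweight} and \eqref{exactG}. This proves \eqref{claim}.

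Since $\widehat\Pi=\Pi$ on $\mot_G$, we deduce that
$$W_9\FP_{0,0}\ \subset\ W_9\Zodd=\Q\oplus\Q\,\zetam(3)\ .$$

Finally, let $G=K_4$ and $\omega=\Omega_G/\Psi_G^2$. By \eqref{K4zero} and \eqref{exactG}, the class of $\omega$ in $\NN_G$ comes from the facets. Their factors have at most five edges, so $I_G^{\mm}(\omega)\in\Zodd$ by \eqref{claim}. There is no non-zero $5$-form on $\Pro^5$ with only a simple pole along a cubic. Hence $\Fil^5\mot_G=0$, and $\mot_G$ has weights $\leq8$. It follows that $I_G^{\mm}(\omega)=a+b\,\zetam(3)$ with $a,b\in\Q$. Its period is $6\,\zeta(3)$ \cite{CKT}, and $\zeta(3)$ is irrational \cite{Ap}. Thus $a=0$ and $b=6$. \qed

\end{document}
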